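\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\Om{\Omega}
\def\vol{{\rm Vol}_g}
\def\dv{\,{\rm dvol}_g}
\def\one{\mathbf 1}

\title{Regularity of optimal clamped plates\\ and of free boundaries without a maximum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the sets of given volume that minimize the first eigenvalue or the buckling load of a clamped plate in a closed Riemannian manifold. Boundary regularity for fourth order problems of this kind has so far been confined to the plane. We show in every dimension that optimal sets exist, and that their boundary is smooth on a relatively open and dense subset. This subset contains every point that has an approximate normal, and it carries the whole exterior harmonic measure. The main step is a general theorem: flat free boundaries are $C^{1,\beta}$ for the Alt--Caffarelli functional built on any positive definite quadratic energy, of any order and with any number of components. Its proof uses neither a maximum principle nor a monotonicity formula.

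\medskip
{\it Keywords:} Shape optimization, clamped plate, buckling load, free boundary regularity, elliptic systems, Riemannian manifold.
\end{abstract}

\section{Introduction and main results}

Throughout, $(M,g)$ is a smooth, closed and connected Riemannian manifold of dimension $n\ge2$. For $\sigma\in\{0,1\}$ and an open set $\Om$ with $0<\vol(\Om)<\vol(M)$, we put
\[
\lambda^{(\sigma)}(\Om)=\min\left\{\frac{\int_\Om(\Delta_gu)^2\dv}{\int_\Om|\nabla^\sigma u|_g^2\dv},\ \ u\in H^2_0(\Om)\setminus\{0\}\right\}.
\]
This is the first eigenvalue of the clamped plate if $\sigma=0$, and its buckling load if $\sigma=1$. Given $V\in(0,\vol(M))$, we look for the open sets $\Om^*$ of volume $V$ such that
\begin{equation}\label{eq:shape}
\lambda^{(\sigma)}(\Om^*)=\min\{\lambda^{(\sigma)}(\Om),\ \Om\subset M\text{ open},\ \vol(\Om)=V\}.
\end{equation}

In $\R^n$, the conjectures of Rayleigh ($\sigma=0$) and of P\'olya and Szeg\H{o} ($\sigma=1$) predict a ball. The first was proved for $n=2,3$ in \cite{Na,AB}. Recent preprints treat it for $n=4,5$ \cite{Su,DSZ1}, and treat the second for $n\le47$ \cite{DSZ2}. On a general manifold there is no candidate, and the basic question is whether optimal sets have a smooth boundary.

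For the first eigenvalue of the Laplacian, this question was answered by Lamboley and Sicbaldi \cite{LS}. They replace the set by the support of a function, trade the volume constraint for a positive Lagrange multiplier, and blow up to reach the Euclidean free boundary problem of Alt and Caffarelli \cite{AC}. We follow the same plan. It ends with the theorem that a flat free boundary is regular \cite{AC,DS}, which rests on the maximum principle, as do the vectorial versions in \cite{CSY,KL,MTV}. For plates, and for systems such as linear elasticity, there is no such principle.

Here is what is known without it. Existence results for the buckling load go back to \cite{ABu}. Minimizers of $\int(\Delta u)^2+|\{u\ne0\}|$ are $C^{1,\gamma}$ by Grunau and M\"uller \cite{GM}, and De Philippis, Hirsch and Nahon \cite{DHN} have obtained the optimal regularity of the state function for systems of any order. For the free boundary itself, the closest work is that of Lamboley and Nahon \cite{LN}. They prove that in the plane it is analytic, apart from isolated corners, near every point where the support has density less than one. They use an epiperimetric inequality and the monotonicity formula of \cite{DKV}, both two-dimensional. To our knowledge, it was not known for $n\ge3$ whether flatness implies regularity, nor whether the free boundary must have a single regular point.

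\medskip
Our first two results concern problem \eqref{eq:shape}.

\begin{theorem}[Existence]\label{th:ex}
For $\sigma\in\{0,1\}$ and $V\in(0,\vol(M))$, problem \eqref{eq:shape} has a solution.
\end{theorem}

\begin{theorem}[Regularity]\label{th:reg}
Let $\Om^*$ solve \eqref{eq:shape}, let $u$ be a first eigenfunction of $\Om^*$, and let $\Gamma$ be the boundary of $\overline{\Om^*}$. Then $\Gamma$ has zero volume and is a disjoint union $\Sigma_{reg}\cup\Sigma_{sing}$ with the following properties.
\begin{enumerate}
\item $\Sigma_{reg}$ is relatively open in $\Gamma$. It is a $C^\infty$ hypersurface, and $\overline{\Om^*}$ lies locally on one side of it. There is $\Lambda>0$ such that the inner trace of $(\Delta_gu)^2$ on $\Sigma_{reg}$ equals $\Lambda$.
\item $\Sigma_{reg}$ contains every point of $\Gamma$ where $\Om^*$ has a measure-theoretic normal, and every point of $\Gamma$ touched by a geodesic ball contained in $M\setminus\overline{\Om^*}$. In particular it is dense in $\Gamma$.
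\item $\Sigma_{sing}$ has zero harmonic measure in $M\setminus\overline{\Om^*}$.
\end{enumerate}
\end{theorem}

We use the boundary of the closure because one can remove closed sets of zero capacity from $\Om^*$ without losing optimality.

The core of the proof holds far beyond plates. Fix integers $m,N\ge1$ and a number $L\ge1$. Let $\mathcal Q$ be the set of quadratic forms $Q$ on $\R^N$-valued symmetric $m$-tensors such that $L^{-1}|\xi|^2\le Q(\xi)\le L|\xi|^2$. For $D\subset\R^n$ open and $u\in H^m(D,\R^N)$, we write
\[
\Om_u=\{u\neq0\},\quad S_u={\rm supp}\,u,\quad\Gamma_u=D\cap\partial S_u,\quad
J_Q(u,B)=\int_BQ(D^mu)+|\Om_u\cap B|.
\]
We call $u$ a {\it $\kappa$-minimizer} of $J_Q$ in $D$ if
\[
J_Q(u,B)\le(1+\kappa)J_Q(w,B)+\kappa|B|\quad\text{for all balls $B\subset D$ and all }w\in u+H^m_0(B).
\]
We call it an {\it almost minimizer} with exponent $\alpha\in(0,1]$ if there are $K,r_0>0$ and a $C^{0,\alpha}$ map $x\mapsto Q_x\in\mathcal Q$ such that $u$ is a $Kr^\alpha$-minimizer of $J_{Q_x}$ in each $B_r(x)\subset D$ with $r\le r_0$.

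\begin{theorem}[Flat free boundaries]\label{th:flat}
There is $\eps_*=\eps_*(n,m,N,L,\alpha)>0$ with the following property. Let $u$ be an almost minimizer with exponent $\alpha$, let $\beta=\alpha/3$, and let $x_0\in\Gamma_u$ satisfy
\begin{equation}\label{eq:flat}
\liminf_{r\to0}\ \min_{|\nu|=1}\ r^{-n}\big|\big(\Om_u\,\triangle\,\{(x-x_0)\cdot\nu>0\}\big)\cap B_r(x_0)\big|<\eps_*.
\end{equation}
Then, near $x_0$, the set $S_u$ is the epigraph of a $C^{1,\beta}$ function. Moreover, for $x\in\Gamma_u$ near $x_0$ there are tensors $A(x)=e(x)\otimes\nu(x)^{\otimes m}$ with $Q_x(A(x))=1$ such that, uniformly in $x$,
\begin{equation}\label{eq:rate}
\int_{S_u\cap B_r(x)}|D^mu-A(x)|^2=O(r^{n+2\beta})\quad\text{as }r\to0.
\end{equation}
\end{theorem}

This covers all polyharmonic energies, as well as the elastic energy $|Du|^2+t({\rm div}\,u)^2$ for every $t\ge0$.

\begin{remark}
One should not expect $\Sigma_{sing}$ to be empty in general, since the planar classification of \cite{LN} includes a corner where $\Delta u$ changes sign. We do not estimate the Hausdorff dimension of $\Sigma_{sing}$, and we do not prove that $\Om^*$ has finite perimeter. In these respects Theorem \ref{th:reg} says less than its second order model in \cite{LS}. The proofs of items 1 and 2 apply unchanged to local minimizers of $\int(\Delta u)^2+|\Om_u|$ in an open subset of $\R^n$.
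\end{remark}

\noindent{\bf About Theorem \ref{th:ex}.} The reformulation and the penalization come from \cite{LS}. The proof that the multiplier is positive has to be different. We show that a zero multiplier would make $\Delta_gu$ continuous, and we exclude this by factoring the equation.

\medskip
\noindent{\bf About Theorem \ref{th:flat}.} If $Q(A)=1$, then $J_Q$ differs from the excess $\int_{\Om_u}Q(D^mu-A)$ by a null Lagrangian. In the classical case this is the usual reason why half-space solutions are minimizers. We use it to run De Giorgi's scheme for minimal surfaces (see \cite{Ma}): Lipschitz approximation, linearization and decay of the excess. The essential point is that the support can be enlarged to a Lipschitz epigraph at a cost in volume proportional to the excess. Once this epigraph is straightened, competitors can be glued by ordinary cut-offs.

\medskip
\noindent{\bf About Theorem \ref{th:reg}.} It remains to find flat points. In \cite{LS} this is done with the monotonicity formula of Weiss \cite{We}. The fourth order formula of \cite{DKV,LN} has an analogue in every dimension, but one of its terms has the wrong sign when $n\ge3$. This term is absorbed if the support lies in a half-space, which is the case after blowing up at a touching point. Mayboroda and Maz'ya \cite{MM} used a related weighted identity for biharmonic functions in convex domains.

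\medskip
\noindent{\bf Description of the paper.} Section \ref{s:not} fixes the notation. Section \ref{s:ex} proves Theorem \ref{th:ex} and shows that optimal eigenfunctions are almost minimizers. Section \ref{s:reg} proves Theorems \ref{th:flat} and \ref{th:reg}.

\section{Basic notation}\label{s:not}

We write $x=(x',x_n)$, $B_r'$ for balls of $\R^{n-1}$, and $B_r^+=B_r\cap\{x_n>0\}$. The last coordinate vector is $\mathbf e_n$. The bilinear form of $Q$ is $Q(\cdot,\cdot)$. We often use that $D^ku=0$ almost everywhere on $\{u=0\}$ for $k\le m$. The rescaling $u_{x,r}(y)=r^{-m}u(x+ry)$ preserves $\kappa$-minimality.

To a pair $a=(e,\nu)\in\R^N\times\mathbb S^{n-1}$ we associate
\[
A=e\otimes\nu^{\otimes m},\qquad \ell_a(x)=\frac{(x\cdot\nu)_+^m}{m!}\,e.
\]
The pair is {\it normalized} if $Q(A)=1$.

For balls with a fixed center, let $I(r)$ be the mean of $|D^mu|^2$ on $B_r$, and let $\Theta(r)$ be the mean of $|D^mu-\fint_{B_r}D^mu|^2$. Let $h$ minimize $\int_{B_r}Q(D^mh)$ in $u+H^m_0(B_r)$, and let $d(r)$ be the mean of $|D^m(u-h)|^2$ on $B_r$. The interior estimates for systems with constant coefficients \cite[Chapter III]{Gi} give, for $\tau\in(0,1)$,
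\begin{equation}\label{eq:camp}
I(\tau r)\le CI(r)+C\tau^{-n}d(r),\qquad \Theta(\tau r)\le C\tau^2\Theta(r)+C\tau^{-n}d(r).
\end{equation}

On $M$ we use a finite atlas of harmonic coordinates, in which $\Delta_g=g^{ij}\partial_{ij}$.

\section{Existence}\label{s:ex}

\subsection{The free boundary formulation}

Fix $\sigma$ and $V$, and consider
\begin{equation}\label{eq:fb}
\lambda=\inf\left\{\frac{\int_M(\Delta_gw)^2\dv}{\int_M|\nabla^\sigma w|_g^2\dv},\ \ w\in H^2(M)\setminus\{0\},\ \vol(\Om_w)\le V\right\}.
\end{equation}
Put $F(w)=\int_M\big((\Delta_gw)^2-\lambda|\nabla^\sigma w|_g^2\big)\dv$. Then $F(w)\ge0$ whenever $\vol(\Om_w)\le V$, and $F$ vanishes at the solutions of \eqref{eq:fb}.

\begin{prop}\label{p:fb}
Problem \eqref{eq:fb} has a solution. For every solution $u$, the function $\Delta_gu$ has no continuous representative, and $\vol(\Om_u)=V$.
\end{prop}

\begin{proof}
Admissible functions vanish on a set of volume at least $\vol(M)-V$. The Poincar\'e inequality and elliptic estimates then give $\|w\|_{H^2}\le C\|\Delta_gw\|_{L^2}$. Hence $\lambda>0$, and a solution exists by Rellich's theorem and Fatou's lemma.

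Let $Y\ne\emptyset$ be the support of the measure $\one_{\{u=0\}}\dv$. Perturbations supported in $M\setminus Y$ do not increase the volume of $\Om_u$, so
\begin{equation}\label{eq:pde}
\Delta_g^2u=\lambda(-\Delta_g)^\sigma u
\end{equation}
in $M\setminus Y$. Let $v=\Delta_gu+\sqrt\lambda\,u$ if $\sigma=0$, and $v=\Delta_gu+\lambda u$ if $\sigma=1$. In $M\setminus Y$ we have $\Delta_gv=\sqrt\lambda\,v$ in the first case and $\Delta_gv=0$ in the second.

If $\Delta_gu$ were continuous, $v$ would be continuous and would vanish on $Y$. The maximum principle would give $v\equiv0$. Then $u$ would be an eigenfunction of $\Delta_g$ on $M$ vanishing on a set of positive volume, which unique continuation forbids.

Finally, if $\vol(\Om_u)<V$, all perturbations with small support are admissible. Then \eqref{eq:pde} holds on $M$ and $u$ is smooth, which we have just excluded.
\end{proof}

\subsection{Penalization of the volume constraint}

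\begin{prop}\label{p:pen}
Let $u$ solve \eqref{eq:fb}. There are $\Lambda\ge0$ and $C$ such that, for every sufficiently small ball $B$ and every $w\in u+H^2_0(B)$,
\begin{equation}\label{eq:pen}
F(w)+\Lambda\delta\ge-C\delta^2,\qquad\text{where }\delta=\vol(\Om_w)-V.
\end{equation}
\end{prop}

\begin{proof}
For a smooth vector field $X$ with flow $\varphi_t$, set $f_X(t)=F(u\circ\varphi_{-t})$ and $v_X(t)=\vol(\varphi_t(\Om_u))-V$. A change of variables shows that both are smooth in $t$, and $v_X'(0)=\int_{\Om_u}{\rm div}_gX\dv$.

Let $p\in M$. The function $\one_{\Om_u}$ is not almost everywhere constant on the connected set $M\setminus\{p\}$. Hence some $X$ vanishing near $p$ has $v_X'(0)<0$. The multiplier rule, applied to compositions of two flows, gives $\Lambda$ such that $f_{X'}'(0)=-\Lambda v_{X'}'(0)$ for all fields $X'$. Since $f_X(t)\ge0$ for small $t>0$, we have $\Lambda\ge0$.

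Let $B$ be contained in a small neighborhood of $p$ where $X=0$. There is $t=O(\delta)$ with $v_X(t)=-\delta$. The function $w\circ\varphi_{-t}$ satisfies the volume constraint, so
\[
0\le F(w\circ\varphi_{-t})=F(w)+f_X(t)=F(w)+\Lambda\delta+O(\delta^2).
\]
A finite covering of $M$ makes the constants uniform.
\end{proof}

\subsection{Positivity of the Lagrange multiplier}

\begin{prop}\label{p:almost}
Let $u$ solve \eqref{eq:fb}. Then $u\in C^1(M)$ and $\Lambda>0$. In harmonic coordinates, $u$ is an almost minimizer with $m=2$, $N=1$, $\alpha=1$ and
\[
Q_x=\Lambda^{-1}P_x,\qquad P_x(\xi)=g^{ik}(x)g^{jl}(x)\xi_{ij}\xi_{kl}.
\]
\end{prop}

\begin{proof}
Let $B\subset B_r(x)$ be small coordinate balls, and let $w=u+\psi$ with $\psi\in H^2_0(B)$. We freeze the coefficients at $x$ in \eqref{eq:pen}. The integral of $(g^{ij}(x)\partial_{ij}w)^2-P_x(D^2w)$ over $B$ does not depend on $\psi$. The terms of $F(w)-F(u)$ that contain $\lambda$ are bounded above by $Cr\|D^\sigma u\|_{L^2(B)}\|D^2\psi\|_{L^2(B)}$, and $\delta^2\le Cr|B|$. Therefore
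\begin{multline}\label{eq:frozen}
\int_BP_x(D^2u)+\Lambda|\Om_u\cap B|\le\int_BP_x(D^2w)+\Lambda|\Om_w\cap B|\\
+Cr\int_B\big(1+|D^2u|^2+|D^2w|^2+|D^\sigma u|^2\big).
\end{multline}
Taking $B=B_r(x)$, and for $w$ the function $h$ of Section \ref{s:not} associated with $P_x$, we get
\begin{equation}\label{eq:d}
d(r)\le C\Lambda+Cr\Big(1+I(r)+\fint_{B_r(x)}|D^\sigma u|^2\Big).
\end{equation}

Suppose that $I(r)\le Cr^{-\gamma}$ locally uniformly in $x$, which is true for $\gamma=n$. The Poincar\'e inequality, summed over dyadic radii, gives the same bound for the means of $|Du|^2$ and $u^2$. Then \eqref{eq:d} and the iteration of \eqref{eq:camp} give $I(r)\le Cr^{-\gamma'}$ for every $\gamma'>\max(\gamma-1,0)$. After finitely many steps the bound holds for every $\gamma>0$, and $u\in C^1$ by Morrey's lemma.

If $\Lambda=0$, then $d(r)\le Cr^{1/2}$, and \eqref{eq:camp} gives $\Theta(r)\le Cr^{1/2}$. By Campanato's theorem $D^2u$ is continuous, against Proposition \ref{p:fb}. Thus $\Lambda>0$. Since $D^\sigma u$ is bounded, \eqref{eq:frozen} now yields $(1-Cr)J_{Q_x}(u,B)\le(1+Cr)J_{Q_x}(w,B)+Cr|B|$.
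\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ex}]
Let $u$ solve \eqref{eq:fb}. The set $\Om^*=\{u\ne0\}\cup\{\nabla u\ne0\}$ is open and has volume $V$. A function of $H^2$ that vanishes, together with its gradient, quasi-everywhere outside an open set belongs to $H^2_0$ of that set \cite[Theorem 9.1.3]{AH}. Hence $\lambda^{(\sigma)}(\Om^*)\le\lambda$. On the other hand, $\lambda\le\lambda^{(\sigma)}(\Om)$ for every open set $\Om$ of volume $V$.
\end{proof}

\section{Regularity}\label{s:reg}

The argument has the following steps:
\begin{itemize}
\item continuity, non-degeneracy and compactness of $\kappa$-minimizers (Sections \ref{ss:apriori} and \ref{ss:comp});
\item flatness at all scales where the excess is small (Section \ref{ss:excess});
\item linearization and decay of the excess, which give Theorem \ref{th:flat} (Sections \ref{ss:lin} to \ref{ss:flat});
\item classification of blow-ups supported in a half-space, which gives Theorem \ref{th:reg} (Sections \ref{ss:weiss} and \ref{ss:end}).
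\end{itemize}
Until the end of Section \ref{ss:flat}, $m$ and $N$ are arbitrary. Constants depend only on $n,m,N,L,\alpha$ unless we say otherwise.

\subsection{A priori regularity and non-degeneracy}\label{ss:apriori}

\begin{lemma}\label{l:morrey}
\begin{enumerate}
\item For $\gamma\in(0,1]$ there are $\kappa_\gamma,C_\gamma>0$ such that every $\kappa_\gamma$-minimizer in $B_R$ satisfies $I(r)\le C_\gamma(R/r)^\gamma(1+I(R))$ for $r\le R$. In particular, for small $\kappa$, the $\kappa$-minimizers are locally bounded in $C^{m-1,1/2}$ in terms of their $H^m$ norm.
\item Let $u$ be an almost minimizer in $D$, and $D'\Subset D$. There is $r_1=r_1(u,D')>0$ such that $\|u_{x,r}\|_{H^m(B_1)}\le C$ whenever $x\in D'$, $r\le r_1$ and $|B_r(x)\setminus\Om_u|\ge|B_r|/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\kappa\le1$, comparison with $h$ gives $d(r)\le C(1+\kappa I(r))$. If $\tau$ is small and $\kappa\le\tau^n$, then \eqref{eq:camp} gives $I(\tau r)\le\tau^{-\gamma}I(r)+C_\tau$. Iteration and Morrey's lemma prove item 1.

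For an almost minimizer, item 1 with $\gamma=\alpha/2$ shows that $Kr^\alpha I(r)\to0$ uniformly on $D'$. Hence $d(r)\le C$ for small $r$, and the second inequality in \eqref{eq:camp} gives $\Theta(r)\le C$ for $r\le r_1$. If $D^mu$ vanishes on a quarter of $B_r$, then $I(r)\le5\Theta(r)$. The Poincar\'e inequality bounds the lower derivatives.
\end{proof}

\begin{lemma}[Non-degeneracy]\label{l:nondeg}
There are $\kappa_0,\eta_0>0$ such that every $\kappa_0$-minimizer in $B_{2r}$ with $J_Q(u,B_{2r})\le\eta_0|B_r|$ vanishes in $B_r$. Moreover, $\kappa_0$-minimizers satisfy $|S_u\setminus\Om_u|=|\Gamma_u|=0$.
\end{lemma}

\begin{proof}
We claim that $J_Q(u,B_1)\le\eta_0|B_1|$ implies $J_Q(u,B_{1/2})\le\eta_0|B_{1/2}|$. Since $|\Om_u\cap B_1|\le\eta_0|B_1|$, the Sobolev--Poincar\'e and H\"older inequalities give $\|u\|^2_{H^{m-1}(B_1)}\le C\eta_0^{1+c}$ for some $c>0$. Divide $B_1\setminus B_{1/2}$ into $k$ annuli of equal width, and choose one on which $J_Q\le C\eta_0/k$. Let $\chi$ be a cut-off equal to $0$ inside this annulus and to $1$ outside it. Comparing $u$ with $\chi u$ in the outer ball of the annulus, we find
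\[
J_Q(u,B_{1/2})\le C\eta_0/k+C_k\eta_0^{1+c}+C\kappa_0.
\]
The claim follows by choosing $k$, then $\eta_0<1/2$, then $\kappa_0$.

Under the hypothesis of the lemma, the claim can be iterated around each point of $B_r$. Thus $\Om_u$ has no point of density one in $B_r$, and $u=0$ there.

At almost every point of $\{u=0\}$ the means of $Q(D^mu)+\one_{\Om_u}$ tend to zero, so that point is not in $S_u$. Finally, $u$ is continuous if $\kappa_0$ is small, so $\Gamma_u\subset S_u\setminus\Om_u$.
\end{proof}

\subsection{Compactness}\label{ss:comp}

\begin{lemma}\label{l:comp}
Let $u_j$ be $\kappa_j$-minimizers of $J_{Q_j}$ in $B_1$, where $\kappa_j\to0$, $Q_j\to Q$ and $u_j\rightharpoonup u$ in $H^m(B_1)$. Then $u$ is a $0$-minimizer of $J_Q$ in every smaller concentric ball. Locally in $B_1$, we have $u_j\to u$ in $H^m$ and in $C^{m-1}$, and $\one_{\Om_{u_j}}\to\one_{\Om_u}$ in $L^1$. Every compact subset of $B_1\setminus S_u$ is disjoint from $S_{u_j}$ for large $j$.
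\end{lemma}

\begin{proof}
We may pass to subsequences, and let $\mu$ be the weak limit of $(1+|D^mu_j|^2)\,dx$. Take $s<t<1$ with $\mu(\partial B_s)=0$, a function $w\in u+H^m_0(B_s)$, and a cut-off $\chi\in C_c^\infty(B_t)$ equal to $1$ on $B_s$. Comparing $u_j$ with $\chi w+(1-\chi)u_j$ and using Rellich's theorem, we get
\[
\limsup J_{Q_j}(u_j,B_s)\le J_Q(w,B_s)+C\mu(\overline{B_t}\setminus B_s).
\]
Let $t\to s$. Both terms of $J_Q$ are lower semicontinuous, so $u$ is a minimizer. The choice $w=u$ shows that both terms converge, which gives the convergence in $H^m$ and $L^1$. The other assertions follow from Lemmas \ref{l:morrey} and \ref{l:nondeg}.
\end{proof}

\subsection{Excess and flatness}\label{ss:excess}

For every tensor $A$ and every $w\in H^m$, we have almost everywhere
\begin{equation}\label{eq:cal}
Q(D^mw)+\one_{\Om_w}=\one_{\Om_w}Q(D^mw-A)+2Q(A,D^mw)+(1-Q(A))\one_{\Om_w}.
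\end{equation}
The integral of $Q(A,D^mw)$ depends only on the boundary data of $w$.

\begin{lemma}\label{l:norm}
If $e\neq0$ and $\ell_a$ is a $0$-minimizer of $J_Q$ in $B_1$, then $a$ is normalized.
\end{lemma}

\begin{proof}
Let $w_t(x)=\ell_a(x+tf(x)\nu)$ with $f\in C_c^\infty(B_1)$. By \eqref{eq:cal},
\[
J_Q(w_t,B_1)-J_Q(\ell_a,B_1)=t(1-Q(A))\int_{\{x\cdot\nu=0\}}f+O(t^2),
\]
and this must be nonnegative for both signs of $t$.
\end{proof}

We define the {\it excess} by
\[
E(x,r,a)=r^{-n}\int_{S_u\cap B_r(x)}|D^mu-A|^2.
\]
We say that $u$ is {\it one-sided} in $B_r(x)$, in the direction $\nu$, if $x\in\Gamma_u$ and $u=0$ on $B_r(x)\cap\{(y-x)\cdot\nu<-r/2\}$. We say that it is {\it $\delta$-flat} there if
\[
B_r(x)\cap\{(y-x)\cdot\nu>\delta r\}\ \subset\ S_u\cap B_r(x)\ \subset\ \{(y-x)\cdot\nu\ge-\delta r\}.
\]

\begin{lemma}\label{l:rigid}
Let $u_j$ be $\kappa_j$-minimizers of $J_{Q_j}$ in $B_1$, with $\kappa_j\to0$ and $Q_j\to Q$. Let $a_j\to a$ be normalized pairs. Assume that $u_j$ is one-sided in $B_1$ in the direction $\nu_j$, and that its excess $E(0,1,a_j)$ tends to zero. Then $u_j\to\ell_a$ as in Lemma \ref{l:comp}. For large $j$, a given compact subset of $B_1\cap\{x\cdot\nu>0\}$ lies in the interior of $S_{u_j}$, and a given compact subset of $B_1\cap\{x\cdot\nu<0\}$ does not meet $S_{u_j}$.
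\end{lemma}

\begin{proof}
The sequence is bounded in $H^m(B_1)$. By Lemma \ref{l:comp}, any limit $u$ satisfies $D^mu=A\one_{\Om_u}$, and it vanishes on $\{x\cdot\nu<-1/2\}$. Hence $D^{m-1}u=\phi\,e\otimes\nu^{\otimes(m-1)}$ with $\nabla\phi=\one_{\Om_u}\nu$. Thus $\phi$ is a nondecreasing function of $x\cdot\nu$. Its slope is one where it is positive, because $D^{m-1}u=0$ almost everywhere outside $\Om_u$. It follows that $\phi=(x\cdot\nu-c)_+$ and $u=\ell_a(\cdot-c\nu)$ for some $c$.

Since $0\in\Gamma_{u_j}$, we have $D^{m-1}u_j(0)=0$, so $c\ge0$. We also have $0\in S_u$ by Lemma \ref{l:comp}, so $c=0$. The last assertions follow from the locally uniform convergence and from Lemma \ref{l:comp}.
\end{proof}

\begin{corollary}\label{c:persist}
For each $\delta\in(0,1/4]$ there is $\eta(\delta)>0$ with the following property. Let $u$ be an $\eta(\delta)$-minimizer in $B_R(x)$, one-sided in the direction $\nu$. Let $a=(e,\nu)$ be normalized, and let $r\le R/2$. If $E(x,s,a)\le\eta(\delta)$ for all $s\in[2r,R]$, then $u$ is $\delta$-flat in $B_r(x)$.
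\end{corollary}

\begin{proof}
By Lemma \ref{l:rigid} and contradiction, there is $\eta(\delta)$ such that one-sidedness in $B_s(x)$ and $E(x,s,a)\le\eta(\delta)$ imply $\delta$-flatness for all radii in $[s/4,s/2]$. This in turn gives one-sidedness in $B_{s/2}(x)$. We iterate with $s=R,R/2,\dots$ as long as $s\ge2r$.
\end{proof}

\subsection{The linearized problem}\label{ss:lin}

Let $a=(e,\mathbf e_n)$ be normalized. Let $\mathcal X$ be the space of those $\zeta\in H^m(B_1^+,\R^N)$ whose traces on $\{x_n=0\}$ satisfy
\[
D^k\zeta=0\quad\text{for }k\le m-2,\qquad\partial_n^{m-1}\zeta\in\R e.
\]
Let $\mathcal X_c$ consist of the $\psi\in\mathcal X$ that vanish near $\partial B_1$ and for which the trace of $\partial_n^{m-1}\psi$ is smooth.

\begin{lemma}\label{l:lin}
Let $\zeta\in\mathcal X$ satisfy $\int_{B_1^+}Q(D^m\zeta,D^m\psi)=0$ for all $\psi\in\mathcal X_c$. Then $\|\zeta\|_{C^{m+1}(\overline{B^+_{1/2}})}\le C\|\zeta\|_{H^m(B_1^+)}$. Moreover, there are $b\in\R^N$ and $\xi\perp\mathbf e_n$ such that
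\[
D^m\zeta(0)=\frac{d}{dt}\Big|_{t=0}(e+tb)\otimes(\mathbf e_n+t\xi)^{\otimes m},\qquad Q(A,D^m\zeta(0))=0.
\]
\end{lemma}

\begin{proof}
By tangential mollification, the equation holds for all $\psi\in\mathcal X$ vanishing near $\partial B_1$. The conditions defining $\mathcal X$ are preserved by tangential translations and by multiplication by smooth functions, and $Q$ is positive definite. The method of difference quotients for coercive problems \cite[Section 9]{Ag} therefore applies. It bounds all tangential derivatives of $\zeta$ in $H^m$, and then the normal derivatives by means of the equation. This gives the estimate.

By the boundary conditions, the homogeneous part of degree $m$ of the Taylor expansion of $\zeta$ at $0$ has the form
\[
\frac{x_n^{m-1}}{(m-1)!}(\xi\cdot x)\,e+\frac{x_n^m}{m!}\,b,
\]
which gives the formula for $D^m\zeta(0)$.

Finally, we test with $\psi=f(x')\chi(x_n/\tau)\,x_n^{m-1}e/(m-1)!$, where $f\in C_c^\infty(B'_{1/4})$ and $\chi\in C_c^\infty([0,1))$ equals $1$ near $0$. On $\{x_n<\tau\}$ we have $D^m\psi=\tau^{-1}p(x_n/\tau)f(x')A+O(1)$, for a function $p$ with $\int_0^1p=-1$. Letting $\tau\to0$ gives $\int_{\{x_n=0\}}f\,Q(A,D^m\zeta)=0$.
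\end{proof}

We now describe the coordinates in which the linearization is carried out. Let $Z=B_1'\times(0,1)$. For $G\in C^\infty(Z)$ and $z\in H^m_{loc}(Z,\R^N)$, define the functions
\[
[G]=\sum_{k=1}^my_n^{k-1}|D^kG|,\qquad\{z\}=\sum_{k=0}^my_n^{k-m}|D^kz|.
\]
If $\{z\}\in L^2(Z)$, Hardy's inequality on vertical lines gives
\begin{equation}\label{eq:hardy}
\|\{z\}\|_{L^2(Z)}\le C\|D^mz\|_{L^2(Z)},\qquad\sum_{k<m}\|y_n^{k+1-m}D^kz\|_{L^2(Z)}\le C\|z\|_{H^{m-1}(Z)}.
\end{equation}
If $[G]\le1/2$, the map $\Phi_G(y)=y+G(y)\mathbf e_n$ is bi-Lipschitz. We then set
\[
T(G,z)=(\ell_a+z)\circ\Phi_G^{-1}\ \text{ in }\Phi_G(Z),\qquad T(G,z)=0\ \text{ below the graph of }G(\cdot,0).
\]
At the point $\Phi_G(y)$ we have $|D^k(\Phi_G^{-1}-{\rm id})|\le Cy_n^{1-k}[G](y)$ for $1\le k\le m$. The chain rule therefore gives
\begin{equation}\label{eq:chain}
\big|(D^mT(G,z))\circ\Phi_G-A-D^mz\big|\le C[G]\,(1+\{z\}).
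\end{equation}
It also gives $y_n^{k-m}|D^kT(G,z)|\circ\Phi_G\le C(1+\{z\})$ for $k\le m$. Hence $T(G,z)$ is of class $H^m$ across the graph as soon as $\{z\}\in L^2(Z)$.

\subsection{Decay of the excess}\label{ss:decay}

\begin{prop}\label{p:decay}
There are $\theta\in(0,1/32)$, $\eps_0>0$ and $C$ with the following property. Let $0<\eps\le\eps_0$, let $u$ be an $\eps^3$-minimizer of $J_Q$ in $B_1$, and let $a=(e,\nu)$ be normalized. Assume that $u$ is one-sided in $B_1$ in the direction $\nu$, and that $E(0,1,a)\le\eps^2$. Then there is a normalized pair $a'=(e',\nu')$ such that
\[
|a'-a|\le C\eps,\qquad E(0,\theta,a')\le\theta\eps^2,
\]
and $u$ is one-sided in $B_\theta$ in the direction $\nu'$.
\end{prop}

\begin{proof}
Consider a sequence $(u_j,Q_j,a_j,\eps_j)$ satisfying the hypotheses, with $\eps_j\to0$. It is enough to prove the conclusion along a subsequence, with $\theta$ and $C$ independent of the sequence. After a rotation and a dilation, $\nu_j=\mathbf e_n$ and the domain is $B_8$. We may assume that $Q_j\to Q$ and $a_j\to a$. We write $S_j=S_{u_j}$, $\ell_j=\ell_{a_j}$ and $\ell=\ell_a$. Lemma \ref{l:rigid} applies to $u_j$. A constant $\delta\in(0,1/4]$ will be fixed in Step 2.

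\medskip
\noindent{\bf Step 1: a Lipschitz epigraph containing the support.} Define
\[
g_j(x')=\min\{y_n+2\delta|x'-y'|,\ y\in S_j\cap\overline{B_4}\}.
\]
This function is $2\delta$-Lipschitz, and $S_j\cap\overline{B_4}\subset\{x_n\ge g_j(x')\}$. By Lemma \ref{l:rigid}, $g_j\to0$ uniformly on $B_3'$. Let $U_j=B_3\cap\{x_n>g_j(x')\}$. We claim that
\begin{equation}\label{eq:added}
|U_j\setminus S_j|\le C_\delta\eps_j^2.
\end{equation}

Let $x\in U_j\setminus S_j$. There is $y\in S_j\cap\overline{B_4}$ with $x_n-y_n>2\delta|x'-y'|$. The segment from $y$ to $x$ contains a point $p\in\Gamma_{u_j}$, and $x_n-p_n>2\delta|x'-p'|$. With $r=\frac32|x-p|$, this gives $x_n-p_n>\delta r$. So $u_j$ is not $\delta$-flat in $B_r(p)$.

By Lemma \ref{l:rigid}, $x_n\le o(1)$ and $p_n=o(1)$, uniformly in $x$. For large $j$ we thus have $r\le1/2$, and $u_j$ is one-sided in $B_1(p)$. Corollary \ref{c:persist} provides $s\in[2r,1]$ with $E(p,s,a_j)>\eta(\delta)$. Since $x\in B_s(p)$, the maximal function of $\one_{S_j\cap B_8}|D^mu_j-A_j|^2$ exceeds $c\,\eta(\delta)$ at $x$. The weak $L^1$ inequality proves \eqref{eq:added}. As $D^mu_j=0$ outside $S_j$, we obtain
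\begin{equation}\label{eq:U}
\int_{U_j}|D^mu_j-A_j|^2\le C_\delta\eps_j^2.
\end{equation}

\noindent{\bf Step 2: straightening.} Let $W_j=x_n-|e_j|^{-2}e_j\cdot\partial_n^{m-1}u_j$. By \eqref{eq:U}, $\|\nabla W_j\|_{L^2(U_j)}\le C_\delta\eps_j$, and the trace of $W_j$ on the graph is $g_j$. Apply the Poincar\'e and trace inequalities to $W_j(y',y_n+g_j(y'))$ on $B_2'\times(0,1)$. They give constants $c_j$, which necessarily tend to zero, such that $\|g_j-c_j\|_{H^{1/2}(B_2')}\le C_\delta\eps_j$. We translate vertically so that $c_j=0$. This moves the original center by $o(1)$.

Let $\varrho\in C_c^\infty(B_1')$ be a mollifier, and let $G_j(y)=(\varrho_{y_n}*g_j)(y')$ for $y\in Z$. This gives the classical straightening $\Phi_j=\Phi_{G_j}$ of a Lipschitz graph, due to Ne\v{c}as and to Dahlberg, Kenig and Stein. For $k\ge1$,
\[
|D^kG_j(y)|\le Cy_n^{-k}\fint_{B'_{y_n}(y')}|g_j-g_j(y')|.
\]
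Hence $[G_j]\le C\delta$ everywhere, and $\|[G_j]\|_{L^2(Z)}\le C\|g_j\|_{H^{1/2}(B_2')}\le C_\delta\eps_j$. Also $y_n^k|D^kG_j|\le C\|g_j\|_{L^\infty(B_2')}\to0$ for $0\le k\le m$.

Put $z_j=u_j\circ\Phi_j-\ell_j$. Then $u_j=T(G_j,z_j)$, where $T$ is formed with $\ell_j$. Since $u_j$ vanishes below the graph, Hardy's inequality and the chain rule give $\{z_j\}\in L^2(Z)$. By \eqref{eq:chain}, \eqref{eq:U} and \eqref{eq:hardy},
\[
\|D^mz_j\|_{L^2(Z)}\le C_\delta\eps_j+C\delta\|D^mz_j\|_{L^2(Z)}.
\]
We now fix $\delta$ so that the last term can be absorbed and $[G_j]\le1/4$. Then $\|\{z_j\}\|_{L^2(Z)}\le C\eps_j$.

Along a subsequence, $z_j/\eps_j\rightharpoonup z$ in $H^m(Z)$ and $g_j/\eps_j\to g_\infty$ in $L^2(B_2')$. With $G=\varrho_{y_n}*g_\infty$, both $[G]$ and $\{z\}$ belong to $L^2(Z)$. By \eqref{eq:hardy} and Rellich's theorem,
\begin{equation}\label{eq:lower}
\sum_{k<m}\Big(\|y_n^kD^k(G_j/\eps_j-G)\|_{L^2(Z)}+\|y_n^{k+1-m}D^k(z_j/\eps_j-z)\|_{L^2(Z)}\Big)\to0.
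\end{equation}

Set $\zeta=z-G\,\partial_n\ell$. Since $\partial_n\ell=y_n^{m-1}e/(m-1)!$, we have $|D^m(G\,\partial_n\ell)|\le C[G]$. The traces of $D^kz$ vanish for $k<m$, those of $D^k(G\,\partial_n\ell)$ vanish for $k\le m-2$, and $G\,\partial_n\ell$ takes its values in $\R e$. Thus $\zeta\in\mathcal X$ and $\|\zeta\|_{H^m(B_1^+)}\le C$.

Locally in $Z$, the maps $\Phi_j$ converge smoothly to the identity, and $\eps_j^{-1}(u_j-\ell_j)\circ\Phi_j=\eps_j^{-1}(z_j+\ell_j-\ell_j\circ\Phi_j)\to\zeta$ in $L^2$. Therefore
\begin{equation}\label{eq:weak}
f_j:=\eps_j^{-1}(D^mu_j-A_j)\one_{S_j}\ \rightharpoonup\ D^m\zeta\,\one_{B_1^+}\quad\text{in }L^2(B_1).
\end{equation}

\noindent{\bf Step 3: comparison.} Let $\mu$ be a weak limit on $\overline Z$ of the measures
\[
\big(\eps_j^{-2}([G_j]^2+\{z_j\}^2)+[G]^2+\{z\}^2\big)\,dy.
\]
Let $s<1$ satisfy $\mu(\partial B_s)=0$, and let $\psi\in\mathcal X_c$ have compact support in $B_s$. We claim that
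\begin{equation}\label{eq:claim}
\limsup_{j\to\infty}\int_{B_s}Q(f_j)\le\int_{B_s^+}Q(D^m(\zeta+\psi)).
\end{equation}

Choose $H\in C_c^\infty(B_s)$ with $\partial_n^{m-1}\psi=-He$ on $\{y_n=0\}$, and put
\[
\tilde G=G+H,\qquad\tilde z=z+\psi+H\,\partial_n\ell.
\]
The derivatives of $\tilde z$ of order less than $m$ have zero trace on $\{y_n=0\}$, so $\{\tilde z\}\in L^2(Z)$. Moreover $\tilde z-\tilde G\,\partial_n\ell=\zeta+\psi$.

Fix $t\in(s,1)$ and a cut-off $\chi\in C_c^\infty(B_t)$ with $0\le\chi\le1$ and $\chi=1$ on $B_s$. For small $\tau>0$, let $\hat G=\tilde G(\cdot+\tau\mathbf e_n)$. This function is smooth on $\overline{B_t^+}$, and $|\hat G-\tilde G|+[\hat G-\tilde G]\to0$ in $L^2(B_t^+)$ as $\tau\to0$. Define
\[
G_j'=(1-\chi)G_j+\chi\eps_j\hat G,\qquad z_j'=(1-\chi)z_j+\chi\eps_j\tilde z.
\]
By the Leibniz rule, on $B_t^+$,
\begin{equation}\label{eq:leib}
\begin{aligned}
[G_j']&\le[G_j]+\eps_j[\hat G]+C_\chi\sum_{k<m}y_n^k|D^k(G_j-\eps_j\hat G)|,\\
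\{z_j'\}&\le\{z_j\}+\eps_j\{\tilde z\}+C_\chi\sum_{k<m}y_n^{k+1-m}|D^k(z_j-\eps_j\tilde z)|.
\end{aligned}
\end{equation}
In particular $[G_j']\le1/2$ for large $j$.

Let $\Phi_j'=\Phi_{G_j'}$, and let $w_j=T(G_j',z_j')$, extended by $u_j$. Since $(G_j',z_j')=(G_j,z_j)$ outside the support of $\chi$, we have $w_j\in u_j+H^m_0(B_3)$. Also $J_{Q_j}(w_j,B_3)$ is bounded. We compare $u_j$ with $w_j$ using \eqref{eq:cal} and $Q_j(A_j)=1$. The contributions of $\Phi_j(Z\setminus B_t)$, and of the region where $w_j$ was defined as $u_j$, cancel exactly. What remains gives
\[
\int_{S_j\cap\Phi_j(B_t^+)}Q_j(D^mu_j-A_j)\le\int_{\Phi_j'(B_t^+)}Q_j(D^mw_j-A_j)+C\eps_j^3.
\]
For large $j$, the domain on the left contains $S_j\cap B_s$ up to a null set. We divide by $\eps_j^2$, pull the right side back by $\Phi_j'$, and split it into two parts.

On $B_s^+$ we have $(G_j',z_j')=\eps_j(\hat G,\tilde z)$. There the Jacobian of $\Phi_j'$ tends uniformly to one, and
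\[
\eps_j^{-1}\big((D^mw_j)\circ\Phi_j'-A_j\big)\to D^m(\tilde z-\hat G\,\partial_n\ell)
\]
almost everywhere. By \eqref{eq:chain} the convergence is dominated by $C([\hat G]+\{\tilde z\})$. As $j\to\infty$ and then $\tau\to0$, this part tends to the right side of \eqref{eq:claim}.

On $B_t^+\setminus B_s$ we have $(\tilde G,\tilde z)=(G,z)$. By \eqref{eq:chain} the integrand is at most $C\eps_j^{-2}([G_j']^2+\{z_j'\}^2)$. By \eqref{eq:lower}, the terms of \eqref{eq:leib} that carry $C_\chi$ disappear in the same double limit. So this part contributes at most $C\mu(\overline{B_t}\setminus B_s)$, with $C$ independent of $\chi$. Letting $t\to s$ proves \eqref{eq:claim}.

\medskip
\noindent{\bf Step 4: conclusion.} By \eqref{eq:weak} and \eqref{eq:claim} with $\psi=0$, the convergence in \eqref{eq:weak} is strong, locally in $B_1$. Then \eqref{eq:claim} shows that $\zeta$ minimizes $\int Q(D^m\zeta)$ under perturbations in $\mathcal X_c$, so Lemma \ref{l:lin} applies.

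With $b$ and $\xi$ from that lemma, let $\nu_j'$ be the direction of $\mathbf e_n+\eps_j\xi$. Let $e_j'$ be the positive multiple of $e_j+\eps_jb$ for which $a_j'=(e_j',\nu_j')$ is normalized. Since $Q(A,D^m\zeta(0))=0$, we have $A_j'=A_j+\eps_jD^m\zeta(0)+o(\eps_j)$ and $|a_j'-a_j|\le C\eps_j$. For $\theta<1/32$,
\[
\lim_{j\to\infty}\eps_j^{-2}\int_{S_j\cap B_{9\theta}}|D^mu_j-A_j'|^2=\int_{B_{9\theta}^+}|D^m\zeta-D^m\zeta(0)|^2\le C\theta^{n+2}.
\]
The ball $B_{9\theta}$ eventually contains the ball of radius $8\theta$ around the original center. In the original variables, $E(0,\theta,a_j')\le C\theta^2\eps_j^2$ for large $j$, and we fix $\theta$ with $C\theta<1$. One-sidedness in $B_\theta$ follows from Lemma \ref{l:rigid}, since $\nu_j'\to\mathbf e_n$.
\end{proof}

\subsection{Proof of Theorem \ref{th:flat}}\label{ss:flat}

We first prove a version at a fixed scale.

\begin{prop}\label{p:eps}
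There is $\eps_1>0$ with the following property. Let $u$ be an almost minimizer in $B_1$ with $r_0=1$, for which $K$ and the $C^{0,\alpha}$ seminorm of $x\mapsto Q_x$ are at most $\eps_1$. Assume that $0\in\Gamma_u$ and that $\|u-\ell_a\|_{H^m(B_1)}\le\eps_1$, where $a$ is normalized for $Q_0$. Then, in $B_{1/8}$, the set $S_u$ is the epigraph of a $C^{1,\beta}$ function with Lipschitz constant at most one, and \eqref{eq:rate} holds for $x\in\Gamma_u\cap B_{1/2}$.
\end{prop}

\begin{proof}
Assume $\nu=\mathbf e_n$, and fix a small $\eps\le\eps_0$. If $\eps_1$ is small, Lemma \ref{l:comp} shows that in $B_{3/4}$ the set $S_u$ differs from $\{x_n\ge0\}$ only inside a thin slab. Hence, for each $x\in\Gamma_u\cap B_{1/2}$, Proposition \ref{p:decay} applies to $u_{x,1/4}$, once $a$ is renormalized for $Q_x$.

We iterate it at the radii $\theta^k/4$, with $\eps\theta^{k\beta}$ in place of $\eps$. This is possible because $\theta\le\theta^{2\beta}$ and $K\theta^{k\alpha}\le(\eps\theta^{k\beta})^3$. The pairs so obtained converge to a pair $a(x)$, normalized for $Q_x$, with
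\[
|a(x)-a|\le C\eps,\qquad E(x,r,a(x))\le C\eps^2r^{2\beta}\quad\text{for }r\le1/4.
\]
This proves \eqref{eq:rate}.

For small $\eps$ it also gives $E(x,r,a)\le\eta(1/4)$ for all $r\le1/4$. By Corollary \ref{c:persist}, within $B_{1/8}(x)$ the cone $\{y_n-x_n>|y-x|/4\}$ lies in $S_u$, and the opposite cone lies in its complement. So, in $B_{1/4}$, the set $S_u$ is the epigraph of a function $f$ with Lipschitz constant at most one.

The function $\phi=|e|^{-2}e\cdot\partial_n^{m-1}u$ vanishes on the graph of $f$. By \eqref{eq:rate}, for each point $x$ of this graph there is a vector $q$, with $|q-\mathbf e_n|\le C\eps$, such that $\int_{S_u\cap B_r(x)}|\nabla\phi-q|^2\le Cr^{n+2\beta}$. For small $r$, the Poincar\'e and trace inequalities give
\[
\min_{c\in\R}\int_{B'_{r/4}(x')}|q'\cdot y'+q_nf(y')-c|^2\,dy'\le Cr^{n+1+2\beta}.
\]
This is Campanato's criterion, in dimension $n-1$, for $f\in C^{1,\beta}$.
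\end{proof}

\begin{proof}[Proof of Theorem \ref{th:flat}]
It is enough to show that some rescaling $u_{x_0,r}$ satisfies the hypotheses of Proposition \ref{p:eps}. Suppose that this fails, for each $j$, for some almost minimizer and some point where \eqref{eq:flat} holds with $\eps_*=1/j$.

We rescale at a sufficiently small radius at which the quantity in \eqref{eq:flat} is less than $1/j$, and we rotate. This gives almost minimizers $u_j$ in $B_1$ whose constants $K$ and H\"older seminorms tend to zero, and such that $\one_{\Om_{u_j}}\to\one_{B_1^+}$. They are bounded in $H^m(B_1)$ by Lemma \ref{l:morrey}. By Lemma \ref{l:comp}, a subsequence converges to a minimizer $u$ with $\Om_u=B_1^+$ up to a null set.

Thus $u$ solves an elliptic system with constant coefficients in $B_1^+$, with zero Dirichlet data on $\{x_n=0\}$. It is smooth up to this hyperplane. As $\tau\to0$, $u_{0,\tau}$ therefore converges in $H^m(B_1)$ to some $\ell_a$ with $\nu=\mathbf e_n$. By Lemma \ref{l:comp}, $\ell_a$ is a nonzero minimizer, and by Lemma \ref{l:norm} the pair $a$ is normalized. For a fixed small $\tau$ and large $j$, the function $(u_j)_{0,\tau}$ then satisfies the hypotheses of Proposition \ref{p:eps}. This is a contradiction.
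\end{proof}

\subsection{A Weiss formula for supports in a half-space}\label{ss:weiss}

From now on, $m=2$ and $N=1$.

\begin{prop}\label{p:weiss}
Let $u\in H^2_{loc}(\R^n)$ be a $0$-minimizer in every ball for $Q(\xi)=|\xi|^2$. Assume that $0\in S_u\subset\{x_n\ge0\}$, and that the functions $u_{0,r}$, $r\le1$, are bounded in $H^2(B_1)$. Then, along a sequence $r\to0$, they converge in $H^2(B_1)$ to one of the functions $\pm\frac12(x_n)_+^2$.
\end{prop}

\begin{proof}
{\bf Step 1: the formula.} Write $u(x)=|x|^2U(s,\omega)$, with $s=\log|x|$ and $\omega=x/|x|$. A dot denotes $\partial_s$, while $\nabla_\omega$ and $\Delta_\omega$ act on the sphere. For compactly supported variations we may replace $|D^2u|^2$ by $(\Delta u)^2$. The energy is then
\[
\iint e^{ns}\big((\mathcal LU)^2+\one_{\{U\ne0\}}\big)\,ds\,d\omega,\qquad\mathcal L=\partial_s^2+(n+2)\partial_s+2n+\Delta_\omega.
\]
We also need $\mathcal L_*=e^{ns}\mathcal Le^{-ns}=\partial_s^2+(2-n)\partial_s+\Delta_\omega$.

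For $\varphi\in C_c^\infty(-\infty,0)$, consider the competitors $U(s+te^{-ns}\varphi(s),\omega)$. After a change of variables, their energy is differentiable in $t$. Its derivative at $t=0$ is the sum of $-\iint\varphi'\one_{\{U\ne0\}}$ and of a quadratic form in $U$ that is continuous on $H^2_{loc}$. We may therefore compute this form for smooth $U$, where it equals $2\iint\mathcal LU\,\mathcal L_*(\varphi\dot U)$.

Modulo derivatives in $s$ of quadratic expressions of order at most two, and modulo divergences on the sphere, we have
\begin{align*}
(\ddot U+\Delta_\omega U)\,\mathcal L_*\dot U&\equiv(2-n)\big(\ddot U^2+|\nabla_\omega\dot U|^2\big),\\
(n+2)\dot U\,\mathcal L_*\dot U&\equiv-(n+2)\big(\ddot U^2+|\nabla_\omega\dot U|^2\big),\\
2nU\,\mathcal L_*\dot U&\equiv2n(n-2)\dot U^2.
\end{align*}
The derivative of the energy vanishes, and so
\begin{equation}\label{eq:weiss}
\left|\iint\varphi\,\big(\ddot U^2+|\nabla_\omega\dot U|^2-(n-2)\dot U^2\big)\right|\le C\iint(|\varphi'|+|\varphi''|)\Big(1+\sum_{k=0}^2|D^kU|^2\Big).
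\end{equation}

\noindent{\bf Step 2: homogeneity.} For almost every $s$, the function $\dot U(s,\cdot)$ is in $H^1_0$ of the hemisphere, whose first Dirichlet eigenvalue is $n-1$. For $\varphi\ge0$, the left side of \eqref{eq:weiss} is thus at least $\iint\varphi\,\dot U^2$. Take $\varphi=1$ on $[-R,-2]$, with transitions of length one. By the bound on $u_{0,r}$, the right side is bounded independently of $R$. Hence $\dot U\in L^2(\{s<-2\})$.

By Lemma \ref{l:comp}, a sequence $u_{0,r}$ with $r\to0$ converges in $H^2_{loc}(\R^n)$ to a nonzero minimizer $u_0$ supported in $\{x_n\ge0\}$. The integrability of $\dot U^2$ gives $u_0=|x|^2U_0(\omega)$.

\medskip
\noindent{\bf Step 3: classification.} For small $t$, the competitors $(1+te^{-ns}\varphi)U_0$ have the same zero set as $U_0$. Differentiating their energy gives
\[
\int_{\mathbb S^{n-1}}(\Delta_\omega U_0+2nU_0)\,\Delta_\omega U_0=0.
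\]
The even function $W(\omega)=U_0(\omega)+U_0(-\omega)$ satisfies the same identity, because its two terms live on opposite hemispheres. Expand $W$ in spherical harmonics $W_l$, with $l$ even, and set $\mu_l=l(l+n-2)$. The identity reads $\sum_l\mu_l(\mu_l-2n)\|W_l\|_{L^2}^2=0$. The coefficients vanish for $l=0,2$ and are positive for $l\ge4$.

So $u_0(x)+u_0(-x)$ is a quadratic form. It vanishes with its gradient on $\{x_n=0\}$, which gives $u_0=\frac c2(x_n)_+^2$ with $c\ne0$. By Lemma \ref{l:norm}, $c=\pm1$.
\end{proof}

\subsection{Proof of Theorem \ref{th:reg}}\label{ss:end}

Let $\Om^*$ and $u$ be as in the statement. By the proof of Theorem \ref{th:ex}, $u$ solves \eqref{eq:fb}. Since $\vol(\Om_u)=\vol(\Om^*)$, we have $S_u=\overline{\Om^*}$ and $\Gamma_u=\Gamma$. By Proposition \ref{p:almost} and Lemma \ref{l:nondeg}, the sets $\Gamma$ and $S_u\setminus\Om_u$ have zero volume. In particular, \eqref{eq:pde} holds in the interior of $S_u$.

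Let $\Sigma_{reg}$ be the set of points of $\Gamma$ near which $S_u$ is a $C^1$ epigraph. It is relatively open. By Theorem \ref{th:flat}, it contains all points with a measure-theoretic normal. By the same theorem it is of class $C^{1,\beta}$, and \eqref{eq:rate} holds locally along it.

\medskip
\noindent{\bf Item 1.} Let $y$ be an interior point of $S_u$ near $x_0\in\Sigma_{reg}$. Let $x\in\Gamma$ be a nearest point in coordinates, and $r=|x-y|$. Subtract from $u$ a quadratic polynomial with Hessian $A(x)$, so that the difference and its gradient have mean zero on $B_r(y)$. Interior estimates for \eqref{eq:pde}, together with \eqref{eq:rate}, give $|D^2u(y)-A(x)|\le Cr^\beta$. The map $x\mapsto A(x)$ is continuous, again by \eqref{eq:rate}. So $u$ is $C^2$ up to $\Sigma_{reg}$ from inside.

The matrix $A(x)$ has rank one, so $Q_x(A(x))=1$ means that $(\Delta_gu)^2=\Lambda$ at $x$. Thus $v=\Delta_gu$ equals a nonzero constant on $\Gamma$ near $x_0$.

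We use the following theorem of Kinderlehrer and Nirenberg \cite[Theorems 1 and 1$'$]{KN}. Let $u$ be $C^2$ up to a $C^1$ hypersurface, on one side of it, with zero Cauchy data. Assume that $u$ solves an elliptic equation $\mathcal F(x,u,Du,D^2u)=0$, where $\mathcal F\in C^{k,\beta}$, $k\ge1$, and $\mathcal F(x_0,0,0,0)\ne0$. Then the hypersurface is $C^{k+1,\beta}$ near $x_0$.

Suppose that $\Sigma_{reg}$ is $C^{k,\beta}$ for some $k\ge1$. We have $\Delta_gu=v$, while $\Delta_gv$ equals $\lambda u$ or $-\lambda v$. Both $u$ and $v$ are locally constant on $\Sigma_{reg}$. By Schauder theory they are $C^{k,\beta}$ up to $\Sigma_{reg}$. Extend $v$ to a $C^{k,\beta}$ function near $x_0$, and apply the theorem to $g^{ij}(x)\partial_{ij}u-v(x)=0$. It shows that $\Sigma_{reg}$ is $C^{k+1,\beta}$. By induction, $\Sigma_{reg}$ is smooth.

\medskip
\noindent{\bf Item 2.} Fix $d_0>0$, small compared with the injectivity radius and the size of the charts. We prove a uniform statement: there is $c>0$ such that, if $x\in\Gamma$ lies on the boundary of a geodesic ball of radius $d\le d_0$ disjoint from $S_u$, then Proposition \ref{p:eps} applies to $u_{x,\rho}$ for some $\rho\in[cd,d]$.

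Otherwise, take counterexamples $(x_j,d_j)$ for $c=j^{-2}$, with $x_j\to x_\infty$, and set $\rho_j=d_j/j$. By Lemmas \ref{l:morrey} and \ref{l:comp}, a subsequence of $u_{x_j,\rho_j}$ converges in $H^2_{loc}(\R^n)$ to a minimizer $u_\infty$ of $J_{Q_{x_\infty}}$. Its support contains the origin and lies in a half-space bounded by a hyperplane through the origin. Its rescalings at the origin are bounded in $H^2(B_1)$, by Lemma \ref{l:morrey}.

After a linear change of variables, Proposition \ref{p:weiss} applies. So there are $\tau\in(0,1)$ and a normalized pair $a$ with $\|(u_\infty)_{0,\tau}-\ell_a\|_{H^2(B_1)}<\eps_1/2$. For large $j$, Proposition \ref{p:eps} then applies to $u_{x_j,\tau\rho_j}$, and $\tau\rho_j\ge d_j/j^2$. This contradiction proves the statement.

All touching points are therefore in $\Sigma_{reg}$. They are dense in $\Gamma$: each point of $\Gamma$ is a limit of points of $M\setminus S_u$, and their nearest points in $S_u$ are touching points.

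\medskip
\noindent{\bf Item 3.} For $y\in M\setminus S_u$, let $\varpi(y)$ be the harmonic measure of the closed set $\Sigma_{sing}$, seen from $y$. Suppose that $d={\rm dist}_g(y,\Gamma)\le d_0$, and let $x\in\Gamma$ be a nearest point. By the uniform statement above, $\Gamma\cap B_{cd/8}(x)$ is a graph with Lipschitz constant at most one, contained in $\Sigma_{reg}$. The harmonic function $\varpi$ takes values in $[0,1]$ and vanishes continuously on this graph.

The boundary H\"older estimate gives $\varpi\le1/2$ at the point of the geodesic from $x$ to $y$ at distance $c'd$ from $x$, for a uniform $c'>0$. Harnack's inequality for $1-\varpi$, in the geodesic ball of center $y$ and radius $d$, then gives $\varpi(y)\le1-c''$ with a uniform $c''>0$. By the maximum principle, this bound holds throughout $M\setminus S_u$.

Along Brownian paths, $\varpi$ tends almost surely to $1$ on the event that the path first meets $S_u$ in $\Sigma_{sing}$. This event must therefore have probability zero, which means that $\varpi\equiv0$. \qed

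\end{document}
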